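\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\Oh}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hU}{\hat U}
\newcommand{\hV}{\hat V}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\title{Counting Patterns in Permutations Is Equivalent to\\ Counting Tanglegram Joins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dudek and Gawrychowski showed that counting a non-trivial pattern of length 4 in a permutation is equivalent to counting 4-cycles in a sparse graph. We extend this equivalence to patterns of every length, and to every linear combination of pattern counts. The role of the 4-cycle is taken by joins described by \emph{tanglegrams}, pairs of binary forests on a common set of leaves. Each tanglegram gets an explicit coefficient, and up to polylogarithmic factors the pattern is exactly as hard as the hardest join whose coefficient is nonzero.

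As a consequence, we count all 5-patterns in $\Oh(n^{1.628})$ time, or in $\Oh(n^{1.589})$ time with the recently announced bound on matrix multiplication. The previous bound was $\Oh(n^{1.725})$. Without fast matrix multiplication we count all 5-patterns in $\Ot(n^{5/3})$ time and all 6-patterns in $\Ot(n^{7/4})$ time,\footnote{The notation $\Ot$ suppresses factors polylogarithmic in $n$.} the latter improving on $\Ot(n^2)$. Both exponents are optimal for combinatorial algorithms under the combinatorial clique conjecture. We also show that for every $k\ge4$ exactly eight patterns of length $k$ can be counted in near-linear time, unless 4-cycles can, and that counting patterns from any recursively enumerable family of unbounded treewidth is $\#\mathrm{W}[1]$-hard.
\end{abstract}

\section{Introduction}

An occurrence of a pattern $\sigma$ of length $k$ in a permutation $\pi$ of length $n$ is a subsequence of $\pi$ whose entries are ordered like those of $\sigma$. For fixed $k$, linear time suffices to decide whether there is an occurrence~\cite{GM}. Counting the occurrences seems to be much harder, and it is counting that is needed in statistics. Kendall's $\tau$, the Bergsma--Dassios $\tau^*$ and Hoeffding's $D$ are linear combinations of counts of patterns of length 2, 4 and 5, respectively; see~\cite{EZL}. We call any fixed rational linear combination of pattern counts a \emph{statistic}. The list of the counts of all $k!$ patterns of length $k$ is the \emph{$k$-profile}.

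Even-Zohar and Leng~\cite{EZL} computed the 3-profile and the counts of eight \emph{trivial} 4-patterns in $\Ot(n)$ time, and the whole 4-profile in $\Ot(n^{3/2})$ time. Dudek and Gawrychowski~\cite{DG} explained the difference: counting any of the other sixteen 4-patterns is equivalent to counting 4-cycles in a graph with $n$ edges. For longer patterns no such characterisation was known.

\begin{question}\label{q:equiv}
Which problem plays the role of the 4-cycle for an arbitrary pattern or statistic?
\end{question}

There has been progress on the algorithmic side. Beniamini and Lavee~\cite{BL} computed the 5-profile in $\Ot(n^{7/4})$ time, and the 6- and 7-profiles in $\Ot(n^2)$ time. Diehl and Verri~\cite{DV} gave an $\Ot(n^{5/3})$ algorithm for certain combinations of 5-patterns. Very recently, Ben-Eliezer and Even~\cite{BE} brought the time for the 5-profile down to $\Ot(n^{2-2/(\omega+5)})=\Oh(n^{1.725})$, where $\omega$ is the exponent of matrix multiplication. They also showed how to count 6-patterns \emph{approximately} in $\Ot(n^{7/4})$ time.

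\begin{question}\label{q:small}
What are the right exponents for the 5-profile and the 6-profile?
\end{question}

\paragraph{Related work.}
The \emph{incidence graph} of $\sigma$ joins two entries if they are consecutive in position or in value. We call its treewidth the treewidth of $\sigma$. Berendsohn, Kozma and Marx~\cite{BKM} count a pattern of treewidth $t$ in $\Oh(n^{t+1})$ time, and any $k$-pattern in $n^{k/4+o(k)}$ time. Gaspers~\cite{Gaspers} recently lowered the constant $1/4$ to $253/1215$. Jel\'inek and Kyn\v{c}l~\cite{JK} asked whether bounded treewidth is the only reason for a class of patterns to be easy to detect. For counting, Jel\'inek, Opler and Pek\'arek~\cite{JOP} proved hardness for classes with the so-called long path property, and left open whether every class of unbounded treewidth has this property.

\paragraph{Our contribution.}
A \emph{tanglegram} $T$ is a pair of binary forests on the same leaves. It describes a join with a table for every leaf and a variable for every internal node. In Section~\ref{se:prelim} we define a number $c_\varphi(T)$ for every statistic $\varphi$. For a single pattern $\sigma$ and a tanglegram with $|\sigma|$ leaves, it is the signed number of ways of drawing $T$ so that its leaves form $\sigma$. Our main result answers Question~\ref{q:equiv}.

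\begin{theorem}\label{thm:main}
Let $\varphi$ be a statistic involving patterns of length at most $k$, and let $\gamma\ge1$. Then $\varphi$ can be evaluated in $\Ot(n^\gamma)$ time if and only if, for every tanglegram $T$ with at most $k$ leaves and $c_\varphi(T)\neq0$, the join of $T$ can be counted in $\Ot(n^\gamma)$ time.
\end{theorem}

The theorem of~\cite{DG} is the case of a single 4-pattern. For length 5 just one new problem appears, the join of a tanglegram $Q$ defined in Section~\ref{se:short}. Its complexity lies between those of counting 4-cycles and counting 5-cycles.

\begin{theorem}\label{thm:tri}
Every statistic involving patterns of length at most 5 can be evaluated in $\Ot(n)$ time, or is equivalent to counting 4-cycles, or is equivalent to counting the join of $Q$.
\end{theorem}

Next, we answer Question~\ref{q:small} for combinatorial algorithms, in the usual informal sense of algorithms that avoid fast matrix multiplication.

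\begin{theorem}\label{thm:algo}
The 5-profile can be computed in $\Ot(n^{3\omega/(\omega+2)})$ time. Combinatorially, the 5-profile can be computed in $\Ot(n^{5/3})$ time and the 6-profile in $\Ot(n^{7/4})$ time.
\end{theorem}

The first bound is $\Oh(n^{1.628})$ for $\omega<2.372$~\cite{ADVXXZ}, and $\Oh(n^{1.589})$ with the bound $\omega\le9/4$ of the recent preprint~\cite{OpenAI}.

\begin{theorem}\label{thm:lower}
Let $\eps>0$ be small. Counting the pattern $23451$ in $\Oh(n^{5/3-\eps})$ time implies counting 5-cliques in $N$-node graphs in $\Ot(N^{5-3\eps})$ time. Computing the 6-profile in $\Oh(n^{7/4-\eps})$ time implies counting 7-cliques in $\Ot(N^{7-4\eps})$ time. Both reductions are combinatorial.
\end{theorem}

The combinatorial clique conjecture (see~\cite{FKZ}) says that no combinatorial algorithm detects a $q$-clique in $\Oh(N^{q-\eps})$ time. Under this conjecture the exponents $5/3$ and $7/4$ are therefore optimal. Finally, we obtain two dichotomies for patterns of arbitrary length.

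\begin{theorem}\label{thm:eight}
Let $k\ge4$. Eight patterns of length $k$ can be counted in $\Ot(n)$ time: those obtained from $12\cdots k$ by optionally swapping the first two entries and optionally swapping the last two, and their reversals. Counting 4-cycles reduces to counting any other pattern of length $k$.
\end{theorem}

\begin{theorem}\label{thm:tw}
Let $\mathcal C$ be a recursively enumerable set of patterns of unbounded treewidth. Given $\sigma\in\mathcal C$ and $\pi$, counting the occurrences of $\sigma$ in $\pi$ is $\#\mathrm W[1]$-hard with parameter $|\sigma|$.
\end{theorem}

Since bounded treewidth gives polynomial time~\cite{BKM}, this settles the counting analogue of the question of Jel\'inek and Kyn\v{c}l. We do not improve the running times for $k=4$, for $k=7$ or for large $k$, and we do not know whether the join of $Q$ is as hard as counting 5-cycles.

\paragraph{Overview of the methods.}
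As in~\cite{DG}, we group tuples of points by the way their coordinates branch in a binary trie. This turns inequalities into equalities of prefixes, and hence pattern counts into joins. In the other direction we recover equalities by inclusion--exclusion over small perturbations, as in~\cite{DG,BKM}. Similar two-way reductions are known for intersection joins~\cite{ACKO}.

The difficulty is that the points of a permutation carry no labels. Different drawings of a tanglegram may give the same pattern, and their contributions may cancel in the second reduction. To get an equivalence, the first reduction must cancel in exactly the same way. We achieve this by expanding the order of the points into commutators with the Baker--Campbell--Hausdorff formula. The form of the result is modelled on the theorem of Curticapean, Dell and Marx~\cite{CDM} that a linear combination of homomorphism counts is as hard as its hardest term.

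\section{Preliminaries}\label{se:prelim}

We identify a permutation $\pi$ with the points $(i,\pi(i))$ and write $\#_\sigma(\pi)$ for the number of occurrences of $\sigma$. Throughout, $\varphi=\sum_\sigma a_\sigma\#_\sigma$ is a statistic with $1\le|\sigma|\le k$, and $k$ is a constant. A problem \emph{reduces} to other problems if an instance of size $n$ can be solved in $\Ot(n)$ time with calls to these problems on instances of total size $\Ot(n)$. Such reductions preserve running times $\Ot(n^\gamma)$ for all $\gamma\ge1$. In running times, $\omega\in[2,3]$ is any constant such that $N\times N$ matrices can be multiplied in $\Oh(N^\omega)$ operations.

\paragraph{Inflations.}
For $\tau$ of length $j$ and $m\in\mathbb N^j$, let $\tau[m]$ be obtained by replacing the $i$-th point with a tiny increasing run of $m_i\ge0$ points. Then $\#_\sigma(\tau[m])$ is the sum of $\prod_i\binom{m_i}{s_i}$ over all $s$ with $\tau[s]=\sigma$. Hence $\varphi(\tau[m])$ is a polynomial in $m$ of degree at most $k$. Define
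\[
\varphi^*(\tau)=\text{the coefficient of } m_1m_2\cdots m_j \text{ in } \varphi(\tau[m]).
\]
We have $\varphi^*(\tau)=a_\tau$ if $|\tau|=k$. The values on shorter patterns will correct for tuples with repeated points. For indices $i_1,\dots,i_j$, not necessarily distinct, let $\pi\langle i_1,\dots,i_j\rangle$ be $\pi[m]$, where $m_i$ is the number of times $i$ is listed.

\begin{lemma}\label{le:taylor}
Let $P(m)=\varphi(\pi[m])$. Then $\partial_{i_1}\cdots\partial_{i_j}P(0)=\varphi^*(\pi\langle i_1,\dots,i_j\rangle)$, and
\[
\varphi(\pi)=\sum_{j=1}^k\frac1{j!}\sum_{i_1,\dots,i_j\in[n]}\varphi^*(\pi\langle i_1,\dots,i_j\rangle).
\]
\end{lemma}
\begin{proof}
Let $u_i$ be the $i$-th unit vector. The derivative is the coefficient of $t_1\cdots t_j$ in $P(\sum_s t_su_{i_s})$. The permutation $\pi[\sum_s t_su_{i_s}]$ is the inflation of $\pi\langle i_1,\dots,i_j\rangle$ by $t_1,\dots,t_j$ in some order, which gives the first claim. The second is Taylor's formula for $P(1,\dots,1)$, as $P(0)=0$.
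\end{proof}

\paragraph{Tanglegrams.}
A \emph{forest} on $[j]$ is a sequence of rooted trees whose leaves are labelled bijectively by $[j]$ and whose internal nodes have a left and a right child. A tree may be a single leaf. The set of leaves below an internal node is a \emph{cluster}. A cluster with two leaves is a \emph{cherry}, and a tree with three leaves is a \emph{triple}.

For a set $S$ of clusters of a forest $F$, we \emph{flip} $S$ by swapping the two children at every cluster of $S$. Let $F^S$ be the word that lists the leaves from left to right after the flips. Different sets $S$ give different words. We put
\[
[F]=\sum_S(-1)^{|S|}F^S,
\]
a formal combination of words. If words are multiplied by concatenation, a tree with subtrees $A,B$ gives the commutator $[A][B]-[B][A]$, and a forest gives the product over its trees.

Two orderings $w,w'$ of $[j]$ define a permutation, in which the point of $p\in[j]$ has as coordinates the ranks of $p$ in $w$ and in $w'$. Let $\Phi(w,w')$ be the value of $\varphi^*$ on this permutation, and extend $\Phi$ bilinearly.

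\begin{definition}
A \emph{tanglegram} is a pair $T=(F,G)$ of forests on $[j]$. A \emph{layout} of $T$ is a choice of flips $S$ in $F$ and $S'$ in $G$. Its \emph{pattern} is the permutation defined by $F^S$ and $G^{S'}$, and its \emph{sign} is $(-1)^{|S|+|S'|}$. The \emph{coefficient} of $T$ is $c_\varphi(T)=\Phi([F],[G])$.
\end{definition}

For example, let $F$ consist of the cherries $\{1,2\},\{3,4\}$ and $G$ of the cherries $\{1,3\},\{2,4\}$. The patterns of the sixteen layouts are the sixteen non-trivial 4-patterns, that is, those which a horizontal and a vertical line can split into four non-empty quadrants.

\subsection{Joins}

A \emph{join} consists of variables and tables. Every table has a fixed set of variables. In an instance it holds \emph{rows}, which are assignments to these variables, with positive integer weights. A \emph{solution} is an assignment to all variables that restricts to a row of every table, and its weight is the product of the weights of these rows. To \emph{count} the join is to find the total weight of its solutions. The size $n$ of an instance is its number of rows, and weights are at most $n^{\Oh(1)}$.

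The join of a tanglegram $(F,G)$ has a variable for every cluster of $F$ and a separate variable for every cluster of $G$. It has a table for every leaf $p$, whose variables are the clusters containing $p$. The join of a graph has a variable for every node and a table for every edge. The example above gives the join of the 4-cycle, and counting it is equivalent to counting 4-cycles in an undirected graph with $n$ edges~\cite[Section~2.2]{DG}.

We use the following standard facts.
\begin{itemize}
\item Splitting each table by the binary digits of its weights gives $\Ot(1)$ instances with unit weights~\cite{DG}. A variable that occurs in only one table can be summed out into the weights.
\item When we construct an instance, we may make a variable constant. A table with at most one non-constant variable can be \emph{switched off} by listing all values of that variable with weight one.
\item Suppose the variables are arranged in the bags of a tree decomposition, so that the variables of each table lie in a common bag. If for each bag we have a list of at most $M$ assignments that includes the restrictions of all solutions, then dynamic programming counts the join in $\Ot(n+M)$ time~\cite{Yannakakis}.
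\end{itemize}

\begin{lemma}\label{le:acyclic}
For every tanglegram, either its join can be counted in $\Ot(n)$ time or counting 4-cycles reduces to it. The former holds if the clusters of one of the forests form a chain under inclusion.
\end{lemma}
\begin{proof}
Call two variables adjacent if their clusters intersect. In a clique of this graph the clusters of each forest form a chain. Any leaf common to the smallest members of the chains lies in all of them, so every clique is contained in a table. If the graph is chordal, it has a tree decomposition whose bags are cliques, and the join can be counted in $\Ot(n)$ time.

Otherwise take an induced cycle of length at least 4. Every table contains at most two of its variables, and if two, then consecutive ones. Take a unit-weight instance of the 4-cycle join and extend it to the length of this cycle with equality tables. Copy its tables to all tables that contain the corresponding pairs of variables. Make the other variables constant and switch off the other tables. The count is preserved.

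Finally, if $C\subset C'$ are clusters of one forest, then the closed neighbourhood of $C$ is contained in that of $C'$. They cannot both lie on an induced cycle of length at least 4. Such a cycle therefore alternates between the forests and contains two disjoint clusters of each.
\end{proof}

\subsection{Counting Cycles}

The next lemma is the weighted counting version of algorithms of Alon, Yuster and Zwick~\cite{AYZ} and Yuster and Zwick~\cite{YZ}. We include the short proof.

\begin{lemma}\label{le:cycles}
The join of a cycle of length 4, 5 or 6 can be counted combinatorially in $\Ot(n^{5/3})$ time. The join of a 5-cycle can be counted in $\Ot(n^{3\omega/(\omega+2)})$ time.
\end{lemma}
\begin{proof}
The degree of a value of a variable is the number of rows containing it. By splitting into $\Oh(1)$ instances, we may assume that all values of a variable lie on the same side of each threshold used below. A variable with degrees at least $D$ has at most $n/D$ values. Trying each of them leaves a path, so this takes $\Ot(n^2/D)$ time in total.

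For the first claim we may thus assume that all degrees are below $n^{1/3}$. Cut the cycle into two paths with at most three edges. Each has at most $n^{5/3}$ solutions, and we use the two paths as bags.

For the second claim let $\delta=(\omega-1)/(\omega+2)\ge1/4$, so that $1+2\delta=\omega(1-\delta)=3\omega/(\omega+2)$. As $2-2\delta\le1+2\delta$, we may assume that all degrees are below $n^{2\delta}$. Call a variable light if its degrees are below $n^\delta$. If two adjacent variables are light, then the 3-edge path through them and the remaining 2-edge path each have at most $n^{1+2\delta}$ solutions. Otherwise we sum out every light variable by listing the at most $n^{1+\delta}$ paths with two edges through it. The remaining variables have at most $n^{1-\delta}$ values each, and the count is the trace of a product of at most five matrices of that dimension.
\end{proof}

\section{Equivalence of Counting Patterns and Tanglegram Joins}\label{se:equiv}

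We start with a one-dimensional statement. For distinct $\ell$-bit strings $x_1,\dots,x_j$, let $\ord(x)$ be the word that lists the indices $p\in[j]$ by increasing $x_p$. A \emph{test} for a forest $F$ is a 0/1-valued function of $x$ given by a conjunction of
\begin{enumerate}[(i)]
\item conditions that each concern a single string $x_p$, and
\item for each cluster $C$ of $F$, the condition that all $x_p$ with $p\in C$ have the same first $\lambda_C$ bits, for a given $\lambda_C\ge0$.
\end{enumerate}
We show that the order of the strings can be expanded so that a test for $F$ is always accompanied by the full signed sum $[F]$.

\begin{lemma}\label{le:expansion}
For fixed $j$, one can construct in $\ell^{\Oh(1)}$ time a list of $\Oh(\ell^{j-1})$ terms $(\alpha_s,F_s,\chi_s)$, where $\alpha_s\in\mathbb Q$, $F_s$ is a forest on $[j]$ and $\chi_s$ is a test for $F_s$, such that for all distinct $\ell$-bit strings
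\[
\ord(x)=\sum_s\alpha_s\,\chi_s(x)\,[F_s].
\]
\end{lemma}
\begin{proof}
We work in the $\mathbb Q$-algebra spanned by the words over $[j]$ without repeated letters. The product of two words is their concatenation, or zero if they share a letter. We write $e_p$ for the one-letter word $p$. All power series below are finite sums. The Baker--Campbell--Hausdorff theorem (see~\cite[Chapter~3]{Reutenauer}) states that
\begin{equation}\label{eq:bch}
\log(\exp a\,\exp b)=a+b+H(a,b),
\end{equation}
where $H$ is a fixed rational combination of iterated commutators of $a$ and $b$, each with at least two arguments. Those with more than $j$ arguments vanish here.

For a binary string $z$, let $W(z)$ be the product of $1+e_p$ over all $p$ such that $x_p$ begins with $z$, taken in increasing order of $x_p$. Let $L(z)=\log W(z)$. For $d=\ell,\dots,0$ we build a list $\Lambda_d$, independent of $x$, of terms $(\alpha,A,\chi)$. Here $A$ is a single tree on a subset of $[j]$, and $\chi$ is a test for $A$ that forces the strings of all its leaves to share their first $d$ bits. The list will satisfy, for every $z$ of length $d$,
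\begin{equation}\label{eq:inv}
L(z)=\sum_{(\alpha,A,\chi)\in\Lambda_d}\alpha\,\chi(x)\,\mathbf 1\{x_p\text{ begins with }z\text{ for all leaves }p\text{ of }A\}\,[A].
\end{equation}

For $d=\ell$ we take the $j$ single leaves, with $\alpha=1$ and the empty test. This is correct because at most one $x_p$ equals $z$, and $\log(1+e_p)=e_p$.

For $d<\ell$ we have $W(z)=W(z0)W(z1)$, so \eqref{eq:bch} gives
\[
L(z)=L(z0)+L(z1)+H(L(z0),L(z1)).
\]
The tests in $\Lambda_{d+1}$ force agreement on $d+1$ bits. Hence $L(z0)+L(z1)$ is the right-hand side of \eqref{eq:inv} taken over $\Lambda_{d+1}$, and we copy $\Lambda_{d+1}$ to $\Lambda_d$.

Next, substitute \eqref{eq:inv} into each commutator of $H$ and expand. A summand selects terms $(\alpha_i,A_i,\chi_i)\in\Lambda_{d+1}$, the $i$-th one coming from $L(zb_i)$ for a bit $b_i$. It vanishes unless the trees $A_i$ have disjoint leaf sets. If they do, the commutator of the $[A_i]$ is $[A]$, where $A$ joins the $A_i$ according to the bracketing. We add $A$ to $\Lambda_d$, with the product of the $\alpha_i$ and of the coefficient from $H$. Its test consists of all the $\chi_i$, the conditions that bit $d+1$ of every leaf of $A_i$ is $b_i$, and $\lambda_C=d$ for the new clusters. These last conditions are implied by the indicator in \eqref{eq:inv}, so \eqref{eq:inv} holds for $d$.

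By induction on $r$, every list has $\Oh(\ell^{r-1})$ trees with $r$ leaves. Indeed, a new such tree is made of at least two smaller ones, so each of the $\ell$ steps adds $\Oh(\ell^{r-2})$ of them.

Finally, let $z$ be the empty string. Then $\ord(x)$ is the part of degree $j$ of $W(z)=\sum_{r\le j}L(z)^r/r!$. Expanding the powers by \eqref{eq:inv} gives sequences of trees that partition $[j]$. These are forests, and the products of the tests of their trees are tests for them.
\end{proof}

Applying the expansion to both coordinates gives the first half of Theorem~\ref{thm:main}.

\begin{lemma}\label{le:forward}
Evaluating $\varphi$ reduces to counting the joins of the tanglegrams $T$ with at most $k$ leaves and $c_\varphi(T)\ne0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{le:taylor} it suffices to sum $\varphi^*(\pi\langle i_1,\dots,i_j\rangle)$ over all tuples, for each $j\le k$. Let $x_p$ be the binary representation of $i_p$ followed by that of $p$. Let $y_p$ be that of $\pi(i_p)$ followed by that of $p$. With fixed-width representations these strings have length $\ell=\Oh(\log n)$, and they are distinct in each coordinate. Copies of a repeated point are ordered in the same way in both coordinates. Therefore, by Lemma~\ref{le:expansion},
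\[
\varphi^*(\pi\langle i_1,\dots,i_j\rangle)=\Phi(\ord(x),\ord(y))=\sum_{s,t}\alpha_s\alpha_t\,c_\varphi(F_s,F_t)\,\chi_s(x)\chi_t(y).
\]
There are $\Ot(1)$ pairs $(s,t)$, and we skip those with coefficient zero. For each of the others, the sum of $\chi_s(x)\chi_t(y)$ over all tuples is the count of an instance of the join of $(F_s,F_t)$. To build table $p$, go through all $i_p\in[n]$ for which $x_p$ and $y_p$ meet their conditions of type (i). For each, add one to the weight of the row that assigns to every cluster $C\ni p$ the first $\lambda_C$ bits of $x_p$ (for $F_s$) or of $y_p$ (for $F_t$). The instance has at most $jn$ rows.
\end{proof}

For the converse we turn rows into points, sorted by their values along the two forests. We then flip clusters in all possible ways. A tuple of rows that is not a solution does not notice one of the flips, and so it cancels.

\begin{lemma}\label{le:backward}
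If $c_\varphi(T)\ne0$, then counting the join of $T$ reduces to evaluating $\varphi$.
\end{lemma}
\begin{proof}
Let $T=(F,G)$ have $j$ leaves. We may assume unit weights and integer values. Fix a set $S$ of clusters of $F$. Suppose that leaf $p$ lies in the $h$-th tree of $F$ and in the clusters $C_1\supset\dots\supset C_d$. A row $r$ of table $p$ gets the key
\[
(h,\ r(C_1),\ b_1,\ r(C_2),\ b_2,\ \dots,\ r(C_d),\ b_d),
\]
where $b_i$ is 0 or 1 according to whether $p$ is in the left or the right child of $C_i$ after flipping $S$. Sort all rows lexicographically by their keys. Rows of different tables $p,q$ are never tied: their keys differ in $h$, or at the latest in the bit of the smallest cluster containing $p$ and $q$. Ties within a table are broken arbitrarily. Do the same for $G$ and a set $S'$. The two orders define a permutation $\pi_{S,S'}$ with a point for every row.

Inflate every point from table $p$ to $t_p$ points. The value of $\varphi$ is a polynomial in $t_1,\dots,t_j$ of degree at most $k$, which we interpolate from $(k+1)^j$ evaluations on permutations of length at most $kn$. By the chain rule and Lemma~\ref{le:taylor}, the coefficient of $t_1\cdots t_j$ is
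\[
\sum_{r=(r_1,\dots,r_j)}\Phi\big(w_S(r),w'_{S'}(r)\big).
\]
Here $r_p$ ranges over table $p$, and $w_S(r)$ and $w'_{S'}(r)$ are the two orders of the chosen rows, written as words over $[j]$. Adding these numbers with signs $(-1)^{|S|+|S'|}$, we obtain
\begin{equation}\label{eq:signed}
\sum_r\Phi\Big(\sum_S(-1)^{|S|}w_S(r),\ \sum_{S'}(-1)^{|S'|}w'_{S'}(r)\Big).
\end{equation}

Fix $r$. Call a cluster $C$ of $F$ \emph{active} if there are leaves $p,q$ in different children of $C$ such that $r_p$ and $r_q$ agree on $C$ and on all its ancestors. Only a comparison between such a pair can be decided by the bit of $C$. So if some cluster is not active, flipping it never changes $w_S(r)$, and the first argument in \eqref{eq:signed} is zero.

Suppose instead that all clusters of $F$ are active. By induction from the leaves upwards, all rows $r_p$ with $p\in C$ agree on $C$ and its ancestors: this holds within each child of $C$, and the pair $p,q$ links the two children. Thus the rows agree on all variables of $F$. Conversely, whenever they do, $w_S(r)=F^S$ and the first argument is $[F]$.

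The same applies to $G$. Hence $r$ contributes $c_\varphi(T)$ to \eqref{eq:signed} if it is a solution, and zero otherwise. We divide by $c_\varphi(T)$.
\end{proof}

This proves Theorem~\ref{thm:main}. Together with Lemma~\ref{le:acyclic} it gives:

\begin{corollary}
Every statistic can be evaluated in $\Ot(n)$ time or is at least as hard as counting 4-cycles.
\end{corollary}

\section{Hard Patterns}\label{se:hard}

In this section $\varphi=\#_\sigma$. For a tanglegram with $|\sigma|$ leaves, $c_\varphi(T)$ is then the sum of the signs of the layouts with pattern $\sigma$. To prove hardness we need tanglegrams for which this sum does not cancel.

A \emph{gridding} of $\sigma$ partitions its positions into intervals, called columns, and its values into intervals, called bands. Its \emph{cell graph} is the simple bipartite graph on the columns and bands with an edge for every non-empty cell. In all layouts of a tanglegram each tree occupies the same interval. The trees therefore define a gridding, and \emph{every leaf stays in the same cell in all layouts}.

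\begin{lemma}\label{le:grid}
If $H$ is the cell graph of a gridding of $\sigma$, then counting the join of $H$ reduces to counting $\sigma$.
\end{lemma}
\begin{proof}
As long as the leftmost point of some column shares its cell with another point, \emph{detach} it, making it a column of its own. Every non-empty cell of the original gridding keeps a point that is not detached. In the end, the leftmost point of every column is alone in its cell.

We build a tanglegram $T=(F,G)$ whose leaves are the points of $\sigma$. For each column, with points $p_1,\dots,p_m$ from left to right, $F$ has the tree $(\cdots((p_1,p_2),p_3)\cdots,p_m)$. For each band, $G$ has an arbitrary tree on its points in increasing order. The trees are listed in their natural order, so the layout without flips has pattern $\sigma$.

Consider any layout with pattern $\sigma$. The leftmost point of a column lies in the cell of $p_1$, which contains no other leaf, so this point is $p_1$. As $p_1$ is in the left child of every cluster of its tree, none of these clusters is flipped. Thus nothing in $F$ is flipped. Now $\sigma$ determines the vertical order of the leaves, so nothing in $G$ is flipped either. Hence $c_\varphi(T)=1$.

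Given a unit-weight instance for $H$, represent each node of $H$ by the root cluster of its band, or of what remains of its column. If that is a single point, the node has degree one and we sum its variable out. Make all other variables constant. Every point that is not detached gets the table of its cell, and the tables of detached points are switched off. This instance for $T$ has the same count, and Lemma~\ref{le:backward} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eight}]
If $\sigma$ contains a non-trivial 4-pattern, then it has a $2\times2$ gridding with four non-empty cells. Its cell graph is a 4-cycle, so Lemma~\ref{le:grid} gives the reduction.

Otherwise, in every subsequence of length 4 the first two entries are both below the last two, or both above them. Among any five entries, the first four share such a comparison with each other choice of four, so all choices have the same direction. It follows that all subsequences of length 4 have the same direction, say ``below''. If $i<j$, $i\le k-2$ and $j\ge3$, then some such subsequence has $i$ in its first half and $j$ in its second half, so $\sigma(i)<\sigma(j)$. Hence $\sigma$ is one of the listed patterns.

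For $k=4$ the listed patterns are the trivial ones~\cite{EZL}. For $k\ge5$ we use rounds of weighted dominance sums, each taking $\Ot(n)$ time. Two rounds give, for every point, the number of points and the number of increasing pairs in its lower-left quadrant, and hence also the number of decreasing pairs. The same holds for the upper-right quadrant. Another $k-5$ rounds sum the products of the appropriate two numbers over all increasing chains that can form the middle $k-4$ entries.
\end{proof}

To apply Lemma~\ref{le:grid} to patterns of large treewidth, we need a gridding that retains much of this treewidth.

\begin{lemma}\label{le:wall}
For every $t$, every pattern of sufficiently large treewidth has a gridding whose cell graph has treewidth at least $t$.
\end{lemma}
\begin{proof}
Let $\Gamma$ consist of a path through the positions of $\sigma$, a path through its values, and the matching that joins $i$ to $\sigma(i)$. Contracting the matching gives the incidence graph, so $\Gamma$ has large treewidth. Contracting some of the path edges and deleting all the others gives the cell graph of a gridding, up to parallel edges.

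Let $W$ be a planar graph of maximum degree 3 and treewidth at least $t$, for instance a wall. Form $W'$ by replacing every edge $uv$ with a new triangle $abc$ and the edges $ua$ and $bv$. Then $W'$ is also planar with maximum degree 3. Every planar graph is a minor of all graphs of sufficiently large treewidth~\cite{RS}, and a minor of maximum degree 3 is a topological minor. So $\Gamma$ contains a subdivision of $W'$.

Every cycle of $\Gamma$ uses a matching edge. In each subdivided triangle we can therefore keep a route from $a$ to $b$ that uses one. This gives a subdivision of $W$ in which every subdivided edge contains a matching edge. Contract the path edges of $\Gamma$ that belong to this subdivision and delete the other path edges. The resulting cell graph has $W$ as a minor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
The cell graphs of the patterns in $\mathcal C$ form a recursively enumerable class, of unbounded treewidth by Lemma~\ref{le:wall}. For every such class, counting homomorphisms from a member $H$ to an arbitrary graph is $\#\mathrm W[1]$-hard with parameter $|H|$~\cite{DJ}. This is the join of $H$ with the edge relation in every table. Given $H$, we search $\mathcal C$ for a pattern $\sigma$ with cell graph $H$ and apply Lemma~\ref{le:grid}. Its constants are computable from $\sigma$, and its polylogarithmic overhead is at most $f(|\sigma|)\cdot n$ for a computable $f$. So this is a parameterised Turing reduction.
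\end{proof}

\section{Counting 5-Patterns and 6-Patterns}\label{se:short}

We first simplify tanglegrams by two rules, each of which leads to an equivalent join.
\begin{enumerate}[(i)]
\item \emph{Remove a cluster that contains all leaves.} An instance splits by the value of this variable into instances of total size $n$. Conversely, the variable can be made constant.
\item \emph{Remove a leaf $p$ if some other leaf $q$ lies in all clusters containing $p$.} Multiply the weight of each row of table $q$ by that of the matching row of table $p$, dropping the row if there is none. In each forest, the parent of $p$ (if any) now has the same leaves as the sibling of $p$. We merge their variables, or sum the variable out if the sibling is a leaf. Conversely, we can make these parents constant and let table $p$ be the projection of table $q$ with unit weights.
\end{enumerate}
A tanglegram with at least two leaves is \emph{irreducible} if neither rule applies. Each of its forests has at least two trees, and each tree has at least two leaves. Let $X(p)$ and $Y(p)$ be the smallest clusters containing $p$ in $F$ and in $G$. Then
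\begin{equation}\label{eq:irr}
X(p)\cap Y(p)=\{p\}\qquad\text{for every leaf }p.
\end{equation}
In particular, the forests have no common cherry. If $p,q$ lie in a tree of $F$ with at most three leaves, then $q\in X(p)$ or $p\in X(q)$, and likewise for $G$. So \eqref{eq:irr} implies:
\begin{enumerate}
\item[$(*)$] If $p,q$ share a tree with at most three leaves in both forests, then both trees are triples, one of $p,q$ is the leaf outside the cherry in $F$, and the other is the leaf outside the cherry in $G$. In particular, the two triples have only $p$ and $q$ in common.
\end{enumerate}

Call a tanglegram \emph{circular} if its leaves can be placed on a cycle so that all clusters are proper arcs. The join of a circular tanglegram with $j$ leaves reduces to the join of a $j$-cycle. Indeed, for every two consecutive leaves we combine the variables of the clusters containing both into one variable, and every table becomes an edge between two combined variables.

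Let $Q$ be the tanglegram with
\[
F=(1,2),\ (3,(4,5))\qquad\text{and}\qquad G=(5,1),\ ((2,3),4).
\]
It is circular, and its layout without flips has pattern $23451$.

\begin{lemma}\label{le:classify}
Up to relabelling, flipping, reordering the trees and exchanging the forests, the following holds for irreducible tanglegrams.
\begin{enumerate}[(a)]
\item The only ones with at most five leaves are the 4-cycle and $Q$.
\item One with six leaves is either circular, or has $G=((b,c),f),\,((d,e),a)$ and one of the following sets of cherries in $F$:
\[
\text{type I: }\{a,f\},\{b,e\},\{c,d\};\qquad\text{type II: }\{a,b\},\{c,d\},\{e,f\}.
\]
In these two types $F$ has at most one more cluster, the union of two of its cherries.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) There are at least four leaves. With four, each forest consists of two cherries and none is shared, which gives the 4-cycle. With five, each forest is a cherry and a triple. If the triples shared only one leaf, the two-leaf tree of $F$ would lie inside the triple of $G$, contradicting $(*)$. So they share exactly two leaves, and $(*)$ determines $Q$.

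(b) A forest on six leaves has three cherries, or consists of two triples, or is a \emph{comb} of the form $(((1,2),3),4),\,(5,6)$.

\emph{One forest is a comb}, say $G$ with the labels above. By \eqref{eq:irr}, $X(4)\subseteq\{4,5,6\}$. As $\{5,6\}$ is not a cherry of $F$, we may assume $X(4)=\{4,5\}$. Also $5\notin X(6)$ and $X(3)\subseteq\{3,4,5,6\}$, so $X(3)$ is $\{3,6\}$ or $\{3,4,5\}$.
\begin{itemize}
\item Let $X(3)=\{3,6\}$. Since $2\notin X(1)$ and $1\notin X(2)$, the siblings of 1 and 2 in $F$ are $\{4,5\}$ and $\{3,6\}$, say in this order. All clusters are arcs of the cycle $1,4,5,6,3,2$.
\item Let $X(3)=\{3,4,5\}$. The sibling of 6 is 1 or 2, say 1, and then the sibling of 2 is $\{3,4,5\}$. All clusters are arcs of the cycle $1,2,3,4,5,6$.
\end{itemize}

\emph{Both forests have three cherries.} No cherry is shared, so the six cherries form a single cycle. Every other cluster is the complement of a cherry, and so is an arc.

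\emph{Both forests consist of two triples.} Let $G=((1,2),3),\,(4,(5,6))$. By $(*)$, one triple of $F$ has exactly two leaves in $\{1,2,3\}$ and the other has exactly two in $\{4,5,6\}$. Applying $(*)$ to these two pairs, we may assume $F=(2,(3,6)),\,(5,(4,1))$. All clusters are arcs of the cycle $1,2,3,6,5,4$.

\emph{$F$ has three cherries and $G$ consists of two triples.} By \eqref{eq:irr}, no cherry of $F$ lies inside a triple of $G$. We get type I if $\{a,f\}$ is a cherry, and type II otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
By Lemma~\ref{le:classify}, every tanglegram with at most five leaves simplifies to a single leaf, to the 4-cycle or to $Q$. The 4-cycle reduces to $Q$: keep the variables $\{1,2\}$, $\{2,3,4\}$, $\{4,5\}$, $\{5,1\}$, make the other two constant, and switch off table 3. So the three problems are ordered by reductions, and by Lemmas~\ref{le:forward} and~\ref{le:backward} the statistic is equivalent to the hardest one that occurs with a nonzero coefficient.
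\end{proof}

It remains to deal with the two non-circular types.

\begin{lemma}\label{le:six}
The joins of types I and II can be counted combinatorially in $\Ot(n^{7/4})$ time.
\end{lemma}
\begin{proof}
Name the clusters of $G$ as $u=\{b,c\}$, $U=\{b,c,f\}$, $v=\{d,e\}$ and $V=\{a,d,e\}$. We may assume that $F$ has a cluster $Z$ with four leaves, since its variable can be constant. Define the sets of variables $\hU=\{U\}$ and $\hV=\{V\}$, with one exception: in type II with $Z=\{a,b,e,f\}$, let $\hU=\{U,Z\}$ and $\hV=\{V,Z\}$. In all cases $\hU$ is contained in tables $b$ and $f$, and $\hV$ in tables $a$ and $e$.

Consider the four sets $\{u,U\}$, $\{v,V\}$, $\hU$ and $\hV$. The degree of an assignment to one of them is the number of rows that contain this assignment. Call it \emph{low} if the degree is below $n^{1/4}$, \emph{high} if it is at least $n^{1/2}$, and medium otherwise. We split into $3^4$ instances, in each of which all assignments to a set belong to one class. A set that is not low has at most $n^{3/4}$ assignments, and a high set has at most $n^{1/2}$.

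If $\{u,U\}$ is not low, we try all its assignments. The remaining clusters of $G$ form a chain, so by Lemma~\ref{le:acyclic} each try takes $\Ot(n)$ time. The same works for $\{v,V\}$. From now on both are low. Then there are at most $n^{5/4}$ consistent pairs of rows of $b$ and $c$, and likewise of $d$ and $e$.

In each remaining case we give a path decomposition. A bag such as $bc+\hV$ consists of the variables of tables $b$ and $c$ together with $\hV$. If neither $\hU$ nor $\hV$ is high, we use the two bags
\[
bcf,\qquad ade.
\]
A pair of rows of $b$ and $c$ determines $\hU$, so it extends to fewer than $n^{1/2}$ rows of $f$. The other bag is symmetric.

Otherwise, by the symmetry $a\leftrightarrow f$, $b\leftrightarrow e$, $c\leftrightarrow d$, we may assume that $\hV$ is high. We use the following bags, in this order.
\begin{center}
\begin{tabular}{lll}
case & bags & numbers of assignments\\\hline
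type I & $de,\quad bc+\hV,\quad f+\hV$ & $n^{5/4},\ n^{7/4},\ n^{3/2}$\\
type II, $\hU$ not low & $b+\hV,\quad c+\hV,\quad d+\hU,\quad e+\hU$ & $n^{3/2},\ n^{3/2},\ n^{7/4},\ n^{7/4}$\\
type II, $\hU$ low & $b+\hV,\quad cf+\hV,\quad de$ & $n^{3/2},\ n^{7/4},\ n^{5/4}$
\end{tabular}
\end{center}
For the bag $cf+\hV$, a row of $c$ and an assignment to $\hV$ together determine $\hU$, which leaves fewer than $n^{1/4}$ rows of $f$. The other bounds are products of the bounds above, and all lists can be generated within them.

In type I, table $a$ is contained in $f+\hV$. In type II, table $a$ is contained in $b+\hV$ and table $f$ in $e+\hU$. So every table lies in a bag. The variables $u,U,v,V$ and the cherries of $F$ occupy consecutive bags in each line. So does $Z$, because it is either the union of two cherries that occupy adjacent or overlapping ranges of bags, or it is the exceptional cluster $\{a,b,e,f\}$, which lies in every bag.
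\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
Apply Lemma~\ref{le:forward} to every pattern and simplify the resulting tanglegrams. By Lemma~\ref{le:classify}, those with at most five leaves are trivial or reduce to the join of a 5-cycle. Those with six leaves reduce to the join of a cycle of length at most 6, or to type I or II. Lemmas~\ref{le:cycles} and~\ref{le:six} give the claimed bounds.
\end{proof}

The matching lower bounds use the technique of clique embeddings~\cite{LVW,FKZ}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that $K_1,\dots,K_q$ are pairwise intersecting sets of leaves of a tanglegram, and that every leaf is in at most $t$ of them. Suppose also that each $K_i$ is given as a cluster or as the union of two intersecting clusters. Then counting $q$-cliques in an $N$-node graph reduces to an instance of the join of size $\Oh(N^t)$, as follows. The value of a cluster is a tuple of nodes, with one node $z_i$ for each $K_i$ that uses this cluster. Table $p$ has a row for every choice of pairwise adjacent nodes $z_i$, indexed by the sets $K_i$ that contain $p$. The two clusters of a set share a leaf, so they receive the same $z_i$. Any two sets share a leaf, so all $z_i$ are pairwise adjacent. Hence the solutions are exactly the ordered $q$-cliques.

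In $Q$ take the five arcs of three consecutive leaves. Each is a cluster or a union of two intersecting cherries, and we get $q=5$ and $t=3$. We claim that $Q$ has a nonzero coefficient for $23451$. Only the leaves 3 and 4 share a cell, so a second layout with the same pattern would exchange them. In the layout without flips the triple of $F$ reads $3,4,5$. After the exchange it would read $4,3,5$, which separates the cherry $\{4,5\}$. Thus the coefficient is 1, and Lemma~\ref{le:backward} gives the first claim.

For the second claim take type I without the cluster $Z$, and the seven sets
\[
U\cup\{a,f\}\ \text{(twice)},\qquad V\cup\{a,f\}\ \text{(twice)},\qquad u\cup\{b,e\},\qquad v\cup\{b,e\},\qquad\{c,d\}.
\]
They pairwise intersect and every leaf lies in four of them, so $q=7$ and $t=4$. No two leaves share a cell, so different layouts have different patterns. The tanglegram therefore has coefficient $\pm1$ for the pattern of any of its layouts, and Lemma~\ref{le:backward} applies again.
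\end{proof}

\end{document}
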